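# The geometric $R$-matrix for all nodes of all untwisted affine types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frieden lifted the combinatorial $R$-matrix of affine type $A$ to a positive birational map between products of Grassmannians. We construct such a map for every untwisted affine type and every pair of nodes of the finite Dynkin diagram, with orbits in the affine Grassmannian in place of Grassmannians. The map is a positive isomorphism of decorated geometric crystals, and it satisfies the Yang–Baxter relation. Tropicalization gives a uniform family of finite affine crystals of the Langlands dual type. For all nodes in the classical types, and for the cominuscule nodes of $E_6$ and $E_7$, these are the Kirillov–Reshetikhin crystals, and our map tropicalizes to the combinatorial $R$-matrix.

## 1. Introduction

Many algorithms in the theory of crystal bases become piecewise-linear maps in suitable coordinates, and these maps are often tropicalizations of birational maps defined by group theory. This paper gives such a description of the combinatorial $R$-matrix beyond type $A$.

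### 1.1. Affine crystals and the combinatorial $R$-matrix

The Kirillov–Reshetikhin (KR) modules of a quantum affine algebra are indexed by a node $r$ of the finite Dynkin diagram and an integer $s\ge1$. In the nonexceptional types they have crystal bases $B^{r,s}$ [OS], for which type-by-type models are known [FOS]. The combinatorial $R$-matrix is the unique isomorphism
$$B^{r,s}\otimes B^{r',s'}\to B^{r',s'}\otimes B^{r,s}.$$

Outside type $A$, most KR crystals are reducible as classical crystals. Jang and Scrimshaw [JS] recently gave a uniform model for the classically irreducible ones, and they list a uniform construction for arbitrary nodes as an open problem.

### 1.2. Geometric lifting

A positive geometric crystal tropicalizes to a crystal of the Langlands dual type, and a decoration cuts out a subcrystal [BK1, BK2, Na]. Lifts of the combinatorial $R$-matrix for the first node were found in type $A$ [Ya, LP] and in several other nonexceptional types [KOTY, KNO2]. Frieden [F1, F2] treated all pairs of nodes in type $A$.

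For other nodes, even the geometric crystals have mostly been missing. Kashiwara, Nakashima and Okado conjectured that they exist for every node [KNO1, Conj. 1.2]. The most general construction we know is due to Okado [Ok]. He obtains positive decorated geometric crystals for the cominuscule nodes, except for the last node of $C_n^{(1)}$ and the spin nodes of $D_n^{(1)}$. His proofs are case by case, with computer calculations in types $E_6^{(1)}$ and $E_7^{(1)}$, and $R$-matrices are not considered.

### 1.3. The affine Grassmannian

Let $G$ be any simple group of adjoint type, $\widehat{\mathfrak g}$ the corresponding untwisted affine Lie algebra, and $\omega_k$ a fundamental coweight. We replace the Grassmannian by the orbit $\mathrm{Gr}^{\omega_k}$ in the affine Grassmannian, which is an affine bundle over a partial flag variety. Put $\mathbb X_k=\mathrm{Gr}^{\omega_k}\times\mathbb C^\times$, and call the second coordinate the *parameter*. In §3 we define a rational map $g:\mathbb X_k\to G(\mathbb C(\lambda))$.

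**Theorem A.** *For every $G$ and $k$, the map $g$ makes $\mathbb X_k$ a positive decorated $\widehat{\mathfrak g}$-geometric crystal. For all $k,k'$ there is a unique rational map*
$$R:\mathbb X_k\times\mathbb X_{k'}\to\mathbb X_{k'}\times\mathbb X_k,\qquad(\xi,\eta)\mapsto(\eta',\xi'),$$
*which swaps the parameters and satisfies $g(\xi)g(\eta)=g(\eta')g(\xi')$. It is a positive isomorphism of decorated geometric crystals, and it satisfies $R^2=\mathrm{Id}$ and the Yang–Baxter relation.*

Let $B_k(s)$ be the crystal cut out by the decoration when the parameter tropicalizes to $s\ge1$. Define $k^*$ by $\omega_{k^*}=-w_0\omega_k$.

**Theorem B.** *For every $G$ and $k$, $B_k(s)$ is a finite regular crystal for the Langlands dual $\widehat{\mathfrak g}^\vee$, with the classical character of a level $s$ Demazure crystal. The tropicalization of $R$ is the unique isomorphism $B_k(s)\otimes B_{k'}(s')\to B_{k'}(s')\otimes B_k(s)$.*

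*If $G$ has type $A,B,C$ or $D$ and $k$ is arbitrary, or if $G$ has type $E_6$ or $E_7$ and $k$ is cominuscule, then $B_k(s)\cong B^{k^*,s}$. For any two such nodes, $R$ tropicalizes to the combinatorial $R$-matrix.*

In particular, we lift the combinatorial $R$-matrix for all pairs of KR crystals of types $D_n^{(1)}$, $A_{2n-1}^{(2)}$ and $D_{n+1}^{(2)}$. For $G=\mathrm{PGL}_n$ we recover the map of [F2].

### 1.4. Unipotent crystals and the loop group

The element $g(\xi)$ is characterized by its behavior at $0$, at $\infty$, and at one singular point. Similar spaces occur in [HNY, FT], and Lam and Templier [LT] related them to finite type geometric crystals in the cominuscule case. As in [F2], the formal properties of $R$ come from uniqueness of factorization.

The main difficulty is positivity. We use one chart for each element of the Weyl orbit of $\omega_k$, as proposed in [KNO1]. We compute a single transition map, and reach all the others by taking limits. Our main tool is a rule for moving a Chevalley generator past $g(\xi)$, which generalizes the rule for whirls in [LP]. This rule yields a positive chart on $\mathbb X_k\times\mathbb X_{k'}$ in which $R$ is the identity.

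### 1.5. Applications and future directions

We prove the isomorphisms $B_k(s)\otimes B(\Lambda)\cong B(\tau\Lambda)$ of the Kyoto path model for all $G$ and $k$. We also express the coenergy function through a Jacobian.

The set $B_k(s)$ consists of the lattice points of the $s$th dilate of a rational polytope. For the KR crystals in Theorem B, this proves the conjecture of C.-h. Lee recalled in [Ok, §1], where minuscule cases are treated.

Two things are not done here. We do not treat twisted loop groups. For the remaining nodes of the exceptional types, we do not prove that $B_k(s)$ is the crystal basis of a KR module.

### 1.6. Organization

Section 2 collects facts about crystals, and §3 constructs $g$. In §4 we state two technical results, Theorems 4.1 and 4.3. From these we deduce Theorems A and B in §5. Section 6 treats coenergy. Theorems 4.1 and 4.3 are proved in §7 and §8.

### 1.7. Notation

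We take $G$ split and pinned over $\mathbb Q$, with maximal torus $T$, maximal unipotent subgroups $N^\pm$, Weyl group $W_0$, coweight lattice $P^\vee$, simple roots $\alpha_i$ $(i\in I_0)$, and highest root $\theta$. Let $F$ be a field of characteristic zero, and let $K=F(\lambda)$.

The affine root $\alpha+p\delta$ has root subgroup $x_\alpha(a\lambda^{-p})$. Put $I=I_0\sqcup\{0\}$ and $\alpha_0=\delta-\theta$. Each $i\in I$ gives a homomorphism from $\mathrm{SL}_2$ to the loop group. It defines $x_i(a)$, $y_i(a)$, $\alpha_i^\vee(a)$, and the image $\bar s_i$ of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The product of the $\bar s_i$ along a reduced word of $w$ is denoted $\bar w$.

The extended affine Weyl group is $W_0\ltimes\{\lambda^\nu:\nu\in P^\vee\}=W\rtimes\Omega$, and
$$\lambda^\nu(\beta)=\beta-\langle\beta,\nu\rangle\delta .$$
Affine roots and affine Weyl group elements act on $T$ and $P^\vee$ through their finite parts. We write $\mathrm{Inv}(w)=\{\beta>0:w\beta<0\}$.

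Each $\tau\in\Omega$ has a unique lift to $G(\mathbb Z[\lambda^{\pm1}])$, again denoted $\tau$, with $\tau x_i(a)\tau^{-1}=x_{\tau i}(a)$ for all $i\in I$. Indeed, we can arrange this for $i\ne0$ using $T$. It then holds for $i=0$, because some invariant polynomial is nonzero on Kostant's cyclic element.

## 2. Combinatorial background

### 2.1. Highest weight and Demazure crystals

All crystals are for $\widehat{\mathfrak g}^\vee$. Their weights lie in $P_{\rm cl}=\bigoplus_{i\in I}\mathbb Z\Lambda_i$, where $\langle\alpha_i,\Lambda_j\rangle=\delta_{ij}$. The level of $\Lambda$ is $\langle\delta,\Lambda\rangle$, and $P^\vee$ is the level zero sublattice. Put $\tilde\varepsilon=\sum\tilde\varepsilon_i\Lambda_i$ and $\tilde\varphi=\sum\tilde\varphi_i\Lambda_i$, and order $P_{\rm cl}$ coefficientwise.

As in [F2], $\tilde e_i$ acts on the left factor of $a\otimes b$ exactly when $\tilde\varepsilon_i(a)>\tilde\varphi_i(b)$, and $\tilde f_i$ does so exactly when $\tilde\varepsilon_i(a)\ge\tilde\varphi_i(b)$. A crystal is *seminormal* if $\tilde\varepsilon_i,\tilde\varphi_i$ measure the distances to the ends of the $i$-strings. It is *regular* if its restriction to each proper subset of $I$ is a disjoint union of integrable highest weight crystals.

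Let $T_\Lambda$ be the one-element crystal that shifts weights by $\Lambda$. Let $\mathbb Z_j$ be the elementary crystal on $\mathbb Z$, with $\mathrm{wt}(m)=-m\alpha_j^\vee$ and $\tilde\varepsilon_j(m)=m$. Fix a sequence $j_1,j_2,\dots$ in which each element of $I$ occurs infinitely often. We use the following results of Kashiwara [K93, K96]; see also [NZ].

* **(K1)** Let $\mathbf f$ be a monomial in the $\tilde f_i$, and let $N$ be large. The rule $\mathbf fu_\infty\mapsto\mathbf f(0^N)\in\mathbb Z_{j_1}\otimes\dots\otimes\mathbb Z_{j_N}$ identifies $B(\infty)$ with a set of finitely supported sequences. The crystal $B(\Lambda)\subset T_\Lambda\otimes B(\infty)$ is generated from its highest element $u_\Lambda$ by applying $\tilde f_i$ only when $\tilde\varphi_i>0$.
* **(K2)** The Demazure crystals satisfy $B_e(\Lambda)=\{u_\Lambda\}$. If $s_jw>w$, then $B_{s_jw}(\Lambda)$ is the union of the $j$-strings through the elements of $B_w(\Lambda)$ with $\tilde\varepsilon_j=0$.
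* **(K3)** The operators $\tilde e_i^N,\tilde f_i^N$ generate a copy of $B(\Lambda)$ from the highest element of $B(N\Lambda)$. The same holds in finite type.

### 2.2. Recognizing KR crystals

Let $\tau\in\Omega$ be the element with $w=\tau\lambda^{\omega_k}\in W$, and put $\mathcal D(k,s)=B_{w^{-1}}(s\Lambda_{\tau0})$. This Demazure crystal has extremal weight $s\Lambda_0-s\omega_k$. Its classical character is obtained by subtracting $s\Lambda_0$ from all weights.

**Proposition 2.1.** *Let $(G,k)$ be as in the second part of Theorem B. A regular crystal whose character is the classical character of $\mathcal D(k,s)$ is isomorphic to $B^{k^*,s}$.*

*Proof.* Put $r=k^*$. The crystal $B^{r,s}$ exists [KMN2, OS], is regular, and has this character [FL, NS]; see also [FSS, §3]. So the two crystals become isomorphic after restriction to any proper subset of $I$.

The uniqueness theorems for KR crystals say that this forces an isomorphism of affine crystals. See [OS, Prop. 6.1] for $D_n^{(1)}$ with $r\le n-2$ and for $A_{2n-1}^{(2)}$, and [FOS, Thm. 5.7] for $D_{n+1}^{(2)}$ with $r<n$.

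In the remaining cases $\omega_r$ is minuscule, and both crystals are classically irreducible of highest weight $s\omega_r$. The restriction of this representation to the Levi subgroup for $I_0\setminus\{r\}$ is multiplicity-free. Hence the isomorphisms over $I\setminus\{0\}$ and $I\setminus\{r\}$ coincide. ∎

## 3. Geometric and unipotent crystals

### 3.1. The loop group

Let $\mathcal U^+\subset G(K)$ consist of the elements regular at $\infty$ with value in $N^+$. Let $\mathcal U^-$ consist of those regular at $0$ with value in $N^-$. Let $\chi_i:\mathcal U^+\to F$ and $\chi_i^-:\mathcal U^-\to F$ be the homomorphisms that read off the components of $x_i$ and $y_i$. Their kernels are normalized by the $i$th $\mathrm{SL}_2$. Since a morphism $\mathbb P^1\to G$ is constant,
$$G(F[\lambda^{\pm1}])\cap\mathcal U^+\cap\mathcal U^-T=\{1\}.\tag{3.1}$$

For $g=g_-\gamma(g)\in\mathcal U^-T$, put $\varphi_i(g)=\chi_i^-(g_-)$, $\varepsilon_i(g)=\varphi_i(g)\,\alpha_i(\gamma(g))$, and
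$$e_i^c(g)=x_i\Big(\frac{c-1}{\varphi_i(g)}\Big)\,g\,x_i\Big(\frac{c^{-1}-1}{\varepsilon_i(g)}\Big).\tag{3.2}$$
These formulas define a geometric crystal [BK1, Na]; compare [F2, §3.2]. On products,
$$e_i^c(g_1g_2)=e_i^{c_1}(g_1)\,e_i^{c_2}(g_2),\qquad c_1=\frac{c\,\varepsilon_i(g_1)+\varphi_i(g_2)}{\varepsilon_i(g_1)+\varphi_i(g_2)},\quad c_2=\frac c{c_1},\tag{3.3}$$
where the two inner factors $x_i(\cdot)$ cancel. This rule tropicalizes to the tensor product of crystals.

### 3.2. Products of Chevalley generators

Set
$$Y_i(a)=y_i(a)\,\alpha_i^\vee(a^{-1})=x_i(a^{-1})\,\bar s_i\,x_i(a).$$
For $w\in W$, let $U_w$ be the product of the root subgroups for $\mathrm{Inv}(w)$. Let $\mathbf i=(i_1,\dots,i_l)$ be a reduced word of $w$, and let $a\in(F^\times)^l$. The Bruhat decomposition gives a unique factorization
$$b=Y_{\mathbf i}(a):=Y_{i_1}(a_1)\cdots Y_{i_l}(a_l)=u\,\bar w\,v,\qquad u=u(b)\in\mathcal U^+,\quad v=v(b)\in U_w.$$
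Here $u$ and $v$ are polynomial in $\lambda^{-1}$ and in the $a_r^{\pm1}$, and
$$\chi_{i_1}(u)=a_1^{-1},\qquad\chi_{i_l}(v)=a_l.\tag{3.4}$$
In particular, $Y_{\mathbf i}$ is injective.

Let $S\subset F^\times$ be a *semifield*, meaning a nonempty subset closed under sums, products and quotients. Put $T_S=\{h\in T:\alpha_i(h)\in S\text{ for all }i\}$. Let $U^+(w)$, $U^-(w)$ and $L(w)$ be the sets of products along $\mathbf i$ of the $x_i$, $y_i$ and $Y_i$, respectively, with arguments in $S$.

By Lusztig's subtraction-free braid relations [Lu], $U^\pm(w)$ does not depend on $\mathbf i$. The map $b\mapsto b_-$ is a bijection $L(w)\to U^-(w)$ that is monomial in coordinates, and $\gamma(b)$ is determined by $b_-$ through the condition $b\in\mathcal U^+\bar w\,\mathcal U^+$. So $L(w)$ does not depend on $\mathbf i$ either.

By (3.3), $L(w)$ is stable under $e_j^c$ for $c\in S$. Here $e_j^c$ means the identity if $j$ does not occur in $\mathbf i$. The next lemma is a recursive form of the twist map of [BFZ, BZ].

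**Lemma 3.1.** *Suppose $w=w's_j>w'$. The formulas*
$$b=x_j(c)\,b''\,\bar s_j\,x_j(d),\qquad d=\varepsilon_j(b'')+\alpha_j(\gamma(b''))/c$$
*define a bijection $S\times L(w')\to L(w)$, $(c,b'')\mapsto b$, with the following properties.*

1. *We have $c=1/\varphi_j(b)$ and $d=\varepsilon_j(b'')+1/\varepsilon_j(b)$. The operator $e_j$ rescales $c$ and fixes $b''$.*
2. *We have $b=e_j^\kappa(b'')\,Y_j(d)$, where $\kappa=d\,\varepsilon_j(b)$.*
3. *We have $u(b)=x_j(c)\,u(b'')$ and $v(b)=\bar s_j^{-1}v(b'')\,\bar s_j\,x_j(d)$.*

*Consequently $u:L(w)\to U^+(w^{-1})$ is a bijection. If $u(b)=x_{i_l}(c_l)\cdots x_{i_1}(c_1)$, then $\gamma(b)=\prod_r\beta_r^\vee(c_r)$, where $\beta_1,\dots,\beta_l$ enumerate $\mathrm{Inv}(w)$.*

*Proof.* Work modulo $\ker\chi_j^-$, and represent $b''$ by $\left(\begin{smallmatrix}A&0\\B&C\end{smallmatrix}\right)$. Then $d=B/C+A/(cC)$, and $b$ is represented by $\left(\begin{smallmatrix}cC&0\\C&A/c\end{smallmatrix}\right)$. This gives (1), and also $\gamma(b)=s_j(\gamma(b''))\,\alpha_j^\vee(c)$.

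Next, $b=b'Y_j(d)$ with $b'=x_j(c)b''x_j(-1/d)$. By (3.2), $b'=e_j^\kappa(b'')$ for $\kappa=1+cB/A=d\,\varepsilon_j(b)$. This proves (2) and shows that $b\in L(w)$. The inverse map is given by
$$\kappa=1+\varepsilon_j(b')/d,\qquad b''=e_j^{1/\kappa}(b'),\qquad c=\kappa\,\alpha_j(\gamma(b''))/d.$$
Part (3) is immediate, and the last assertions follow by induction. ∎

### 3.3. Geometric crystals on the affine Grassmannian

Fix $\mu=\omega_k$ and $z\in F^\times$, and put $\pi=1-\lambda/z$. The group $G(K)$ acts on $G(F((\pi)))/G(F[[\pi]])$. For $\nu\in P^\vee$, let $p_\nu$ be the coset of $\pi^{-\nu}$, and let $\mathrm{Gr}^\nu$ be its $G(F[[\pi]])$-orbit. The variety $\mathrm{Gr}^\mu$ is smooth and irreducible of dimension $l=\langle2\rho,\mu\rangle$.

Let $N_\nu\subset G$ be the unipotent subgroup whose roots satisfy $\langle\alpha,\nu\rangle>0$. The point $p_\nu$ is fixed by $x_\alpha(F[[\pi]])$ whenever $\langle\alpha,\nu\rangle\ge0$.

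For $\nu\in W_0\mu$, put $w_\nu=\tau\lambda^\nu\in W$, with $\tau$ as in §2.2. This element has length $l$, and
$$w_\nu\alpha_j=\alpha_{\tau j}-\langle\alpha_j,\nu\rangle\delta,\qquad w_{s_j\nu}=s_{\tau j}w_\nu s_j.\tag{3.5}$$
Thus $w_\nu s_j<w_\nu$ if and only if $\langle\alpha_j,\nu\rangle>0$, and $s_{\tau j}w_\nu<w_\nu$ if and only if $\langle\alpha_j,\nu\rangle<0$. Also $U_{w_\nu}\subset N_\nu(F[\lambda^{-1}])$, and
$$N_\nu(K)\cap\bar w_\nu^{-1}\mathcal U^+\bar w_\nu=\lambda^{-\nu}\big(N_\nu(K)\cap\mathcal U^+\big)\lambda^\nu\subset\mathcal U^+.\tag{3.6}$$

Write $\bar w_\nu=\tau h_\nu\lambda^\nu$ with $h_\nu\in T(\mathbb Z)$. For $j\in I_0\setminus\{k\}$ we have $w_\mu\alpha_j=\alpha_{\tau j}$, so $\bar w_\mu x_j(a)\bar w_\mu^{-1}=x_{\tau j}(a)$ and $\alpha_j(h_\mu)=1$. We may therefore define a sign $\sigma=\sigma_k$ by
$$h_\mu=(-\sigma)^{-\mu}.$$

**Definition 3.2.** Let $M(z)$ be the set of $g\in G(F[\lambda^{\pm1},\pi^{-1}])\cap\mathcal U^-T\cap\mathcal U^+\tau$ such that $gp_0\in\mathrm{Gr}^\mu$. For such $g$, put $f_i(g)=\chi_i(g\tau^{-1})$ and $f=\sum_{i\in I}f_i$.

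If $g,g'\in M(z)$ and $gp_0=g'p_0$, then $g^{-1}g'$ is regular at $z$, so it equals $1$ by (3.1). We may thus regard $M(z)$ as a subset of $\mathrm{Gr}^\mu$. We write $g(\xi)$ for the element corresponding to a point $\xi$ of this subset.

Let $b=Y_{\mathbf i}(a)=u\bar w_\nu v$, where $\mathbf i$ is a reduced word of $w_\nu$ and $a\in(F^\times)^l$. Put $D=\pi^{-\nu}$. Then $D^{-1}vD\in N_\nu(F[\lambda^{\pm1}])$. Separating positive from negative affine roots along a central series gives a unique factorization
$$D^{-1}vD=n_+n^{-1},\qquad n_+\in N_\nu(F[\lambda^{-1}])\cap\mathcal U^+,\quad n\in N_\nu(F[\lambda])\cap\mathcal U^-.\tag{3.7}$$
The element $n$ depends polynomially on $v$ and $z^{-1}$, and it equals $1$ at $z^{-1}=0$.

**Proposition 3.3.** *Let $\xi=bp_\nu=u\bar w_\nu p_\nu$, and let $h=h_\nu^{-1}(-z)^{-\nu}$.*

1. *We have $\xi\in M(z)$ and $g(\xi)=b\,D\,n\,h$.*
2. *The map $a\mapsto\xi$ is injective on $(F^\times)^l$.*
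3. *If $\langle\alpha_j,\nu\rangle\le0$, then $f_{\tau j}(\xi)=\chi_{\tau j}(u)$. If $\langle\alpha_j,\nu\rangle\ge0$, then $\varphi_j(g(\xi))=\varphi_j(b)$.*
4. *If $\nu=\mu$ and $z=\sigma t$, then $h=t^{-\mu}$ and $f_{\tau k}(\xi)=\chi_{\tau k}(u)+ta_l$.*

*Proof.* The element $g=bDnh$ lies in $\mathcal U^-T$ and satisfies $gp_0=\xi$. Since $D=\lambda^{-\nu}(-z)^\nu(1-z/\lambda)^{-\nu}$, we have
$$g=u\bar w_\nu Dn_+h=u\,\tau\,(1-z/\lambda)^{-\nu}\,h^{-1}n_+h\in\mathcal U^+\tau .$$
This proves (1), and shows that $f_{\tau j}(\xi)=\chi_{\tau j}(u)+\chi_j(h^{-1}n_+h)$. Part (3) follows because $n$ and $n_+$ lie in $N_\nu(K)$.

For (4), note that $\alpha_k$ is the only root in $\mathrm{Inv}(w_\mu)$ with finite part $\alpha_k$, and that every reduced word of $w_\mu$ ends in $k$. So the $\alpha_k$-component of $D^{-1}vD$ is $a_l(1-\lambda/z)$, and $\chi_k(n_+)=a_l$.

For (2), suppose $b'=u'\bar w_\nu v'$ gives the same point. By (1), $b^{-1}b'\in N_\nu(K)$. Hence $v\,b^{-1}b'\,v'^{-1}=\bar w_\nu^{-1}u^{-1}u'\bar w_\nu$ lies in $\mathcal U^+$ by (3.6). Now (3.1) gives $b=b'$. ∎

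A point of $\mathbb X_k=\mathrm{Gr}^\mu\times\mathbb C^\times$ with parameter $t$ will always be placed at $z=\sigma t$. By part (2) and a dimension count, the map $(a,t)\mapsto(Y_{\mathbf i}(a)p_\nu,t)$ is birational onto $\mathbb X_k$. We call it a *$\nu$-chart*.

By part (1), $g$ is a rational map on $\mathbb X_k$. The operators (3.2) preserve $M(z)$, where they act by
$$e_i^c(\xi)=x_i\big((c-1)/\varphi_i(\xi)\big)\,\xi .$$
So $\mathbb X_k$ is a geometric crystal. Formula (3.2) also gives
$$f(e_i^c\xi)=f(\xi)+\frac{c-1}{\varphi_i(\xi)}+\frac{c^{-1}-1}{\varepsilon_i(\xi)},\tag{3.8}$$
so $f$ is a decoration.

**Remark 3.4.** For $G=\mathrm{PGL}_n$ one finds $\mathrm{Gr}^\mu=\mathrm{Gr}(k,n)$ and $\sigma=(-1)^{k-1}$. The matrix $g(N|t)$ of [F2, §3.3] satisfies Definition 3.2, so it represents our $g$.

### 3.4. The exchange relation

**Lemma 3.5.** *Let $i=\tau j$. Suppose $\xi\in M(z)$, $a\in F^\times$, and $1+af_i(\xi)\ne0$. Then there are $a'\in F^\times$ and $\xi'\in M(z)$ such that*
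$$g(\xi)\,Y_j(a)=Y_i(a')\,g(\xi'),\qquad\frac1{a'}=\frac1a+f_i(\xi),\qquad a=a'+f_i(\xi').\tag{3.9}$$
*In particular, $\xi=Y_i(a')\xi'$. Conversely, every pair $(a',\xi')\in F^\times\times M(z)$ with $a'+f_i(\xi')\ne0$ arises in this way.*

*Proof.* Write $g(\xi)\tau^{-1}=x_i(f_i(\xi))\,r$ with $r\in\ker\chi_i$. For some $r'\in\ker\chi_i$ we have
$$g(\xi)Y_j(a)\tau^{-1}=x_i\big(f_i(\xi)+a^{-1}\big)\,\bar s_i\,x_i(a)\,r'=Y_i(a')\,x_i(a-a')\,r'.$$
Hence $Y_i(a')^{-1}g(\xi)Y_j(a)$ lies in $M(z)$, and its $f_i$ equals $a-a'$. The computation is reversible. ∎

We call the map $(\xi,a)\mapsto(a',\xi')$ the *$j$-exchange*.

## 4. Positivity and tropicalization

### 4.1. Positivity

Let $S\subset F^\times$ be a semifield, let $t\in S$, and let $z=\sigma t$. Put
$$Z_\nu=L(w_\nu)\,p_\nu=U^-(w_\nu)\,p_\nu=U^+(w_\nu^{-1})\,\bar w_\nu p_\nu .\tag{4.1}$$
The last equality is Lemma 3.1. The set $Z_\nu$ is stable under $T_S$.

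**Theorem 4.1.** *The set $Z_\nu$ does not depend on $\nu\in W_0\mu$; denote it by $\mathbb X_k(S,t)$. Each $f_i$ maps $\mathbb X_k(S,t)$ to $S$. For each $j\in I$, the $j$-exchange is a bijection*
$$\mathbb X_k(S,t)\times S\to S\times\mathbb X_k(S,t).$$

The proof is in §7. One may take for $S$ the semifield of subtraction-free rational functions in the coordinates of a chart and any auxiliary variables. Membership in $S$ then means positivity. So the theorem says that all transition maps between charts are positive, as are the exchanges and their inverses.

**Corollary 4.2.** *The maps $\gamma,\varphi_i,\varepsilon_i,e_i,f$ on $\mathbb X_k$ are positive.*

*Proof.* The function $f$ is positive by Theorem 4.1, and $\gamma(\xi)=\gamma(b)\,t^{-\mu}$ in a $\mu$-chart. Given $i$, choose $\nu$ with $\langle\alpha_i,\nu\rangle>0$. By Lemma 3.1 and Proposition 3.3(3),
$$\xi=x_i(c)\,u(b'')\,\bar w_\nu p_\nu,\qquad\varphi_i(\xi)=1/c.\tag{4.2}$$
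So $\varphi_i$ and $\varepsilon_i$ are positive, and $e_i$ rescales the coordinate $c$. ∎

### 4.2. Tropicalization of the geometric crystal structure

To tropicalize, take $F=\mathbb R((q))$, and let $S$ consist of the series with positive leading coefficient. Let $\mathcal X_k(s)\cong\mathbb Z^l$ be the set of $S$-points with $\operatorname{val}t=s$, where we identify two points if their coordinates have the same valuations. This is a crystal, with
$$\mathrm{wt}=\operatorname{val}\gamma,\quad\tilde\varepsilon_i=-\operatorname{val}\varepsilon_i,\quad\tilde\varphi_i=-\operatorname{val}\varphi_i,\quad\tilde e_i=e_i^q,\quad\tilde f_i=e_i^{1/q}.$$
Define
$$B_k(s)=\{\xi\in\mathcal X_k(s):\operatorname{val}f(\xi)\ge0\}.$$
An operator that leaves this set is declared to give $0$.

**Theorem 4.3.** *Let $s,s'\ge1$.*

1. *$B_k(s)$ is a finite regular crystal. In a $\mu$-chart, it is the set of lattice points of the $s$th dilate of a rational polytope.*
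2. *For each dominant $\Lambda$ of level $s$, exactly one $\xi_\Lambda\in B_k(s)$ has $\tilde\varepsilon(\xi_\Lambda)\le\Lambda$. It satisfies $\tilde\varepsilon(\xi_\Lambda)=\Lambda$ and $\tilde\varphi(\xi_\Lambda)=\tau\Lambda$. Moreover, $B_k(s)\otimes B(\Lambda)\cong B(\tau\Lambda)$.*
3. *$B_k(s)\otimes B_{k'}(s')$ is connected.*
4. *The character of $B_k(s)$ is the classical character of $\mathcal D(k,s)$.*

The proof is in §8. It uses §§5.1–5.2 and §6, which depend only on Theorem 4.1.

**Example 4.4.** Let $G$ have type $C_2$, and let $k=1$, which is not cominuscule. Then $w_\mu=s_0s_1s_2s_1$. Lemma 3.1 and Proposition 3.3 give
$$f=\frac1{a_1}+\frac{a_1}{a_2}+\frac{(a_2a_4+a_3)^2}{a_3a_4^2}+ta_4 .$$
With $m_r=-\operatorname{val}a_r$, the polytope is $0\le m_1\le m_2\le m_3/2\le m_4\le s$. It has $6=1+5$ lattice points for $s=1$, and $20=1+5+14$ for $s=2$. This matches the classical decomposition of $B^{1,s}$ in type $D_3^{(2)}$.

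## 5. The geometric $R$-matrix

### 5.1. Definition of $R$

Let $\mu',\tau',t',z'$ be the data for a second node $k'$. The element
$$w_{\mu+\mu'}:=\tau\tau'\lambda^{\mu+\mu'}=(\tau w_{\mu'}\tau^{-1})\,w_\mu$$
is symmetric in $k$ and $k'$, and lengths add in the factorization on the right.

Let $\xi\in\mathbb X_k(S,t)$, and let $\eta=b_\eta p_{\mu'}\in\mathbb X_{k'}(S,t')$ with $b_\eta\in L(w_{\mu'})$. Move $g(\xi)$ past $b_\eta$ by exchanges, one letter at a time. This gives
$$g(\xi)\,b_\eta=b'\,g(\zeta),\qquad b'\in L(\tau w_{\mu'}\tau^{-1}),\quad\zeta=b_\zeta p_\mu,\quad b_\zeta\in L(w_\mu).$$
Put $\Phi_{k,k'}(\xi,\eta)=b'b_\zeta$. By Theorem 4.1, this defines a bijection
$$\Phi_{k,k'}:\mathbb X_k(S,t)\times\mathbb X_{k'}(S,t')\to L(w_{\mu+\mu'}).$$

**Definition 5.1.** The *geometric $R$-matrix* is $R=\Phi_{k',k}^{-1}\circ\Phi_{k,k'}$, where $\Phi_{k',k}$ is taken with parameters $(t',t)$.

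Since $S$ is arbitrary, $R$ is a positive birational map. By definition $R^2=\mathrm{Id}$, and $R$ is the identity on $S$-points when $k=k'$ and $t=t'$.

**Theorem 5.2.** *If $R(\xi,\eta)=(\eta',\xi')$, then $g(\xi)g(\eta)=g(\eta')g(\xi')$.*

*Proof.* Put $D=(1-\lambda/z)^{-\mu}$, $D'=(1-\lambda/z')^{-\mu'}$, and $\mathcal N=(N^+(F[\lambda])\cap\mathcal U^-)T$. Since $\mu'$ is dominant, $D'^{-1}\mathcal ND'\subset\mathcal N$. By Proposition 3.3(1),
$$g(\xi)g(\eta)\in b'g(\zeta)D'\mathcal N\subset b'b_\zeta D\mathcal ND'\mathcal N\subset\Phi_{k,k'}(\xi,\eta)\,DD'\mathcal N .$$
By symmetry, $g(\eta')g(\xi')$ lies in the same coset of $\mathcal N$. Both products also lie in $\mathcal U^+\tau\tau'$, so they are equal by (3.1). ∎

### 5.2. Properties of $R$

*Proof of Theorem A.* Suppose $\xi_1,\dots,\xi_d$ have given, distinct singular points $z_1,\dots,z_d$. Then the product $g(\xi_1)\cdots g(\xi_d)$ determines the $\xi_r$. Indeed, the later factors are regular at $z_1$, so the product sends $p_0$ to $\xi_1$ in the affine Grassmannian at $z_1$. We then cancel $g(\xi_1)$ and repeat. This proves the uniqueness of $R$.

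The functions $\gamma,\varphi_i,\varepsilon_i$ on $\mathbb X_k\times\mathbb X_{k'}$ depend only on $g(\xi)g(\eta)$. So does the decoration, because
$$f(\xi)+f(\eta)=\sum_i\chi_i\big(g(\xi)g(\eta)(\tau\tau')^{-1}\big).$$
By Theorem 5.2, $R$ preserves all of them.

At a generic point, the maps $Re_i^c$ and $e_i^cR$ yield the same product in $G(K)$, by (3.3). The same is true of $R_1R_2R_1$ and $R_2R_1R_2$ on a triple product. Uniqueness of factorization gives $Re_i^c=e_i^cR$ and the Yang–Baxter relation. Together with Corollary 4.2, this proves the theorem. ∎

### 5.3. Tropicalization of $R$

*Proof of Theorem B.* By Theorem A, $R$ tropicalizes to a crystal isomorphism
$$\mathcal X_k(s)\otimes\mathcal X_{k'}(s')\to\mathcal X_{k'}(s')\otimes\mathcal X_k(s)$$
that preserves $\min(\operatorname{val}f(\xi),\operatorname{val}f(\eta))$. It therefore restricts to an isomorphism $B_k(s)\otimes B_{k'}(s')\to B_{k'}(s')\otimes B_k(s)$.

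By Theorem 4.3, the source is connected, and the weight $-s\omega_k-s'\omega_{k'}$ occurs in it exactly once. Hence the isomorphism is unique. The remaining assertions follow from Theorem 4.3 and Proposition 2.1. ∎

## 6. The geometric coenergy function

For a nonzero rational function $h$ on a torus and $m\in\mathbb Z^N$, let $\widehat h(m)$ be the order in $q$ of $h(u_1q^{m_1},\dots,u_Nq^{m_N})$, where the $u_r$ are indeterminates. We call $h\mapsto\widehat h(m)$ a *monomial valuation*. For positive $h$, the function $\widehat h$ is the usual tropicalization.

**Lemma 6.1.** *Let $a\mapsto a'$ be a positive birational map of tori with positive inverse. It takes monomial valuations to monomial valuations, acting on $m$ by its tropicalization. It preserves $\bigwedge d\log a_r$ up to a nonzero constant.*

*Proof.* Substitute $a_r=u_rq^{m_r}$. Then $a'_r=u'_rq^{m'_r}+\cdots$, where $u'$ is a positive function of $u$. No leading terms cancel in the positive formulas for the inverse map, so $u$ is a rational function of $u'$. Hence the $u'_r$ are algebraically independent, which proves the first claim.

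Write $\bigwedge d\log a'_r=\Delta\bigwedge d\log a_r$. The derivations $a_r\,\partial/\partial a_r$ do not decrease monomial valuations, so $\widehat\Delta\ge0$ everywhere. A Laurent polynomial with this property is constant. It therefore suffices to show that $\Delta$ has no pole along any prime divisor $Z$ of the torus.

After an invertible monomial change of $a'$, we may assume that $a'_2,\dots,a'_N$ have order zero along $Z$. A pole requires that $\operatorname{ord}_Za'_1\ne0$ and that $a'_2,\dots,a'_N$ be algebraically independent on $Z$. Then $\operatorname{ord}_Z$ is monomial in $a'$, and hence in $a$. This is impossible, because it is nontrivial and vanishes on every $a_r$. ∎

So the form $\mathrm{vol}=\bigwedge d\log a_r$ on the fibers $\mathrm{Gr}^\mu$ of $\mathbb X_k$ is independent of the chart, up to a constant. For an automorphism $\phi$ of $\mathrm{Gr}^\mu$, write $\phi^*\mathrm{vol}=\mathrm{Jac}(\phi)\,\mathrm{vol}$. In the coordinates of (4.2), $x_i(a)$ acts by $c\mapsto c+a$. Hence
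$$\mathrm{Jac}(x_i(a))=(1+a\varphi_i)^{-1}.\tag{6.1}$$

For $z\ne z'$, the element $g(\xi)$ acts on $\mathrm{Gr}^{\mu'}$ at $z'$. By Theorem 5.2 it sends $\eta$ to $\eta'$. Define a nonzero rational function on $\mathbb X_k\times\mathbb X_{k'}$ by
$$J(\xi,\eta)=\mathrm{Jac}(g(\xi))(\eta).$$

**Proposition 6.2.** *Write $e_i^c(\xi,\eta)=(e_i^{c_1}\xi,e_i^{c_2}\eta)$ and $e_i^c(\eta',\xi')=(e_i^{c_1'}\eta',e_i^{c_2'}\xi')$. Then*
$$J(e_i^c(\xi,\eta))=J(\xi,\eta)\,c_2/c_1'.$$

*Proof.* By (3.2), (3.3) and Theorem 5.2, there are $a,a'$ such that
$$g(e_i^{c_1}\xi)=x_i(a)\,g(\xi)\,x_i(-a'),\qquad e_i^{c_2}\eta=x_i(a')\eta,\qquad e_i^{c_1'}\eta'=x_i(a)\eta'.$$
By (6.1), $x_i(a')$ has Jacobian $1/c_2$ at $\eta$, and $x_i(a)$ has Jacobian $1/c_1'$ at $\eta'$. Now apply the chain rule. ∎

**Corollary 6.3.**

1. *If $k=k'$ and $s=s'$, then $\widehat J$ decreases by $1$ whenever some $\tilde e_i$ acts on the left factor of $\mathcal X_k(s)\otimes\mathcal X_k(s)$.*
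2. *Let $h^\vee=1+\langle\rho,\theta^\vee\rangle$. Up to an additive constant,*
$$H=-\frac1{h^\vee}\Big(\widehat J+\langle\rho,\mathrm{wt}\,\eta'-\mathrm{wt}\,\eta\rangle\Big)$$
*is a coenergy function in the sense of [F2, §2.3].*

*Proof.* By Lemma 6.1, applied to $(c,\xi,\eta)\mapsto(c,e_i^c(\xi,\eta))$, we may tropicalize Proposition 6.2. Under $\tilde e_i$, the function $\widehat J$ then changes by $-m$, where $m=\operatorname{val}c_1'-\operatorname{val}c_2$. Here $m=1$ if $\tilde e_i$ acts on the left factor of both $\xi\otimes\eta$ and $\eta'\otimes\xi'$, $m=-1$ if it acts on the right factor of both, and $m=0$ otherwise.

In case (1) the tropicalization of $R$ is the identity, so $m=1$. In general, $\mathrm{wt}\,\eta'-\mathrm{wt}\,\eta$ changes by $m\alpha_i^\vee$. So $H$ changes by $m\delta_{i0}$, which is the defining recursion for coenergy. ∎

## 7. Proof of the positivity theorem

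In this section we prove Theorem 4.1. Call $Z_\nu$ *$j$-stable* if $f_{\tau j}(Z_\nu)\subset S$ and the $j$-exchange is a bijection $Z_\nu\times S\to S\times Z_\nu$.

### 7.1. Exchanges within one chart

**Lemma 7.1.** *If $\langle\alpha_j,\nu\rangle\le0$, then $Z_\nu$ is $j$-stable.*

*Proof.* Put $i=\tau j$ and $w=w_\nu$.

Suppose first that $\langle\alpha_j,\nu\rangle<0$, so that $s_iw<w$. Each $\xi\in Z_\nu$ has the form $y_i(a_1)\,b_1p_\nu$ with $b_1\in U^-(s_iw)$. By (3.4) and Proposition 3.3(3), $f_i(\xi)=1/a_1$. The exchange gives
$$\xi'=\alpha_i^\vee(a')\,y_i\Big(\frac{a_1}{1+af_i(\xi)}\Big)\,b_1p_\nu\in Z_\nu .\tag{7.1}$$
Conversely, $Y_i(a')Z_\nu\subset Z_\nu$ for all $a'\in S$. So $Z_\nu$ is $j$-stable.

Now suppose $\langle\alpha_j,\nu\rangle=0$. Then $w\alpha_j=\alpha_i$ and $s_iw=ws_j>w$. We claim that $i$ lies in the support of $w$.

If not, choose a node $i'$ outside the support and adjacent to it. The root $w^{-1}\alpha_{i'}$ is $\alpha_{i'}$ plus a nonzero sum of simple roots from the support. It is not simple, so $i'\ne i$, and therefore it does not involve $\alpha_i$. But by (3.5) it is a simple root plus a positive multiple of $\delta$. This contradiction proves the claim.

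It follows that $f_i(\xi)=\chi_i(u)\in S$ for $\xi=bp_\nu$, where $b=u\bar wv\in L(w)$. Since $s_iw=ws_j$, the equation $bY_j(a)=Y_i(a')b'$ defines a bijection $L(w)\times S\to S\times L(w)$. We check that this bijection is the exchange.

The group $U_w$ equals $U_{ws_j}\cap\ker\chi_j$ and is stable under $\bar s_j$. So it is normalized by the $j$th $\mathrm{SL}_2$, and therefore $u(bY_j(a))=u\,x_i(1/a)$. Now (3.4) gives $1/a'=1/a+f_i(\xi)$. Finally, $Y_j(a)$ fixes $p_\nu$, so $\xi=Y_i(a')\,b'p_\nu$. ∎

### 7.2. The first transition

**Lemma 7.2.** *We have $Z_\mu=Z_{s_k\mu}$.*

*Proof.* Put $\nu=s_k\mu$ and $i=\tau k$. Write $w_\mu=w's_k$, so that $w_\nu=s_iw'$. The points of $Z_\mu$ are
$$\xi=b'\,Y_k(a)\,p_\mu,\qquad b'=u'\bar w'v'\in L(w'),\quad a\in S.$$

The finite parts of the roots in $\mathrm{Inv}(w')=s_k(\mathrm{Inv}(w_\mu)\setminus\{\alpha_k\})$ are positive and different from $\alpha_k$. The subgroup of $N^+$ generated by all such finite roots is normalized by $Y_k(a)$, and its $F[[\pi]]$-points fix $p_\mu$. Hence $v'$ fixes the point $Y_k(a)p_\mu=x_k(1/a)p_\nu$.

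Since $\langle\alpha_k,\nu\rangle=-1$, the group $x_k(\pi F[[\pi]])$ fixes $p_\nu$. So we may replace $1/a$ by $\lambda/(az)$, and we obtain
$$\xi=u'\,\bar w'\,x_k\big(\lambda/(az)\big)\,p_\nu .$$
From $\bar w'=\tau h_\mu\lambda^\mu\bar s_k^{-1}$ and $\alpha_k(h_\mu)=-\sigma$, we compute $\bar w'x_k(c\lambda)\bar w'^{-1}=y_i(\sigma c)$. As $z=\sigma t$, this gives
$$\xi=u'\,y_i\big(1/(at)\big)\,\bar w'p_\nu .$$
The root $w'^{-1}\alpha_i$ lies in $\mathrm{Inv}(w_\nu)$, so $x_i(F)$ fixes $\bar w'p_\nu$. Therefore
$$\xi=u'\,x_i(at)\,\bar w_\nu p_\nu .$$
As $b'$ and $a$ vary, $u'x_i(at)$ runs over $U^+(w_\nu^{-1})$, by Lemma 3.1. The lemma now follows from (4.1). ∎

We have $\langle\alpha_j,\mu\rangle\le0$ for all $j\in I\setminus\{k\}$, and $\langle\alpha_k,s_k\mu\rangle<0$. So Lemmas 7.1 and 7.2 show that $Z_\mu$ is $j$-stable for every $j\in I$.

### 7.3. Conclusion of the proof

By induction along $W_0\mu$, the next lemma completes the proof of Theorem 4.1.

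**Lemma 7.3.** *Suppose that $Z_\nu=Z_\mu$ for all $(F,S,t)$, and that $\langle\alpha_j,\nu\rangle>0$. Then $Z_{s_j\nu}=Z_\nu$ for all $(F,S,t)$.*

*Proof.* Put $\nu'=s_j\nu$ and $i=\tau j$. Write $w_\nu=w's_j$ and $w_{\nu'}=s_iw'$. Let $b'$ range over the products of the $Y$'s along a fixed reduced word of $w'$, with nonzero arguments. Set
$$\psi(b',d)=b'\,x_j(d)\,p_{\nu'},\qquad\psi'(c,b')=y_i(c)\,b'\,p_{\nu'}.$$
For $d\ne0$ and $c\ne0$, these are a $\nu$-chart and a $\nu'$-chart, up to monomial changes of coordinates. We must show that the transition maps in both directions are positive. We use the fact that if a positive function has a finite nonzero limit as one variable tends to $0$ or $\infty$, then the limit is positive.

*From $\psi'$ to $\psi$.* Let $c$, $d$, $t$ and the coordinates of $b'$ be indeterminates generating $S$. Since $Z_\nu$ is $j$-stable, it contains $y_i(c)\psi(b',d)$. So this point has positive $\psi$-coordinates. As $d\to0$, it tends to $\psi'(c,b')$, which is a generic point of $\mathbb X_k$. The $\psi$-coordinates of $\psi'(c,b')$ are thus finite nonzero limits of positive functions, so they are positive.

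*The map $\psi$ is an open embedding even when $d=0$ is allowed.* By Proposition 3.3(2), $\psi$ is injective on $\{d\ne0\}$, with image in $M(z)$. It is injective on $\{d=0\}$, because $b'p_{\nu'}$ determines $\psi'(1,b')$.

Moreover, $b'p_{\nu'}\notin M(z)$. Otherwise (3.9) would give $f_i(Y_i(a')b'p_{\nu'})\ne1/a'$ for generic $a'$, contradicting (3.4) and Proposition 3.3(3). So $\psi$, with $t$ included, is an injective morphism between smooth varieties of the same dimension. In characteristic zero, such a morphism is an open embedding.

*From $\psi$ to $\psi'$.* Let $\xi$ be the point whose $\psi$-coordinates are indeterminates. Let $S$ be generated by these, by $t$, and by a further variable $a$. Write $\xi=\psi'(c,b')$. Then $c=1/f_i(\xi)$ is positive. The $j$-exchange of $(\xi,a)$ shows that
$$y_i(-a')\,\xi=\psi'\big(c^2/(c+a),\,b'\big)$$
lies in $Z_\nu$, so its $\psi$-coordinates are positive. As $a\to\infty$, this point tends to $\psi(b',0)$. Since $\psi$ is an open embedding, the coordinates of $b'$ are limits of these positive functions. They are nonzero, so they are positive. ∎

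## 8. Proof of the tropicalization theorem

In this section we prove Theorem 4.3. We use the pair $(F,S)$ of §4.2, and we write $\mathcal O=\mathbb R[[q]]$, $B=B_k(s)$ and $\mathcal X=\mathcal X_k$. Let $(\,,)$ be a $W_0$-invariant inner product on $P^\vee$.

### 8.1. Finiteness

Let $c=c_0q^m$ with $c_0\in\mathbb R_{>0}$. By (3.8),
$$f(e_i^c\xi)=A+\frac c{\varphi_i(\xi)}+\frac1{c\,\varepsilon_i(\xi)},$$
where $A$ is independent of $c$. The valuation of this expression does not depend on $c_0$. It therefore equals $\min(\operatorname{val}A,\ \tilde\varphi_i(\xi)+m,\ \tilde\varepsilon_i(\xi)-m)$. It follows that $B$ is seminormal, as in [BK2].

In a $\mu$-chart, Lemma 3.1 and Proposition 3.3 give
$$f=\sum_i\chi_i(u)+ta_l=\sum_rc_r+ta_l,\qquad\mathrm{wt}=-s\mu+\sum_r(\operatorname{val}c_r)\,\beta_r^\vee .\tag{8.1}$$
Here each $\beta_r$ has positive finite part, and $\operatorname{val}c_r\ge0$ on $B$. So every weight occurs finitely often, and $-s\mu$ occurs once. The set of weights is $W_0$-stable and bounded below in dominance order, so it is finite.

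The sum $\sum_i\chi_i(u)$ is a Laurent polynomial in $a$. Thus $B$ is the set of lattice points of a fixed rational cone that satisfy $\operatorname{val}a_l\ge-s$. This polyhedron is bounded, since it contains $0$ and $B$ is finite. This proves part (1), apart from regularity.

### 8.2. Minimal elements

Extend $T$ by the torus that rescales $\lambda$. The $\alpha_i$, $i\in I$, form a basis of the characters of the extended torus, so each $\Lambda\in P_{\rm cl}$ is a cocharacter of it.

Let $\Lambda$ have level $s$. The map $g\mapsto q^{-\tau\Lambda}g\,q^{\Lambda}$ takes $M(z)$ to $M(q^{-s}z)$. It rescales the coordinates on $U^-(w_\mu)p_\mu$ and commutes with the $e_i^c$. It subtracts $\Lambda$ from $\tilde\varepsilon$, $\tau\Lambda$ from $\tilde\varphi$, and $\langle\alpha_i,\tau\Lambda\rangle$ from $\operatorname{val}f_i$. So it gives an isomorphism
$$\mathcal X(s)\otimes T_\Lambda\cong T_{\tau\Lambda}\otimes\mathcal X(0),\tag{8.2}$$
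which takes $B$ to
$$B^\Lambda=\{\xi\in\mathcal X(0):\operatorname{val}f_i(\xi)\ge-\langle\alpha_i,\tau\Lambda\rangle\text{ for all }i\}.$$

Let $o\in\mathcal X(0)$ be the class of the positive real points. Every positive function has valuation zero at $o$. For dominant $\Lambda$ we have $o\in B^\Lambda$, and we let $\xi_\Lambda$ be the corresponding element of $B$. Then $\tilde\varepsilon(\xi_\Lambda)=\Lambda$ and $\tilde\varphi(\xi_\Lambda)=\tau\Lambda$. The uniqueness in part (2) follows from the next lemma.

**Lemma 8.1.** *If $\xi\in\mathcal X(0)$ and $\tilde\varepsilon(\xi)\le0$, then $\xi=o$.*

*Proof.* Fix $\nu$, and represent $\xi$ by $bp_\nu$ with $b\in L(w_\nu)$ and an arbitrary $t\in\mathbb R_{>0}$. By Proposition 3.3(1),
$$\varepsilon_i(\xi)=\alpha_i(h)\big(\varepsilon_i(b)+\chi_i^-(n)\big).$$
Here $h$ is real, and $\chi_i^-(n)$ is a polynomial in $t^{-1}$ with no constant term. Taking $t$ generic, we get $\operatorname{val}\varepsilon_i(b)\ge\operatorname{val}\varepsilon_i(\xi)\ge0$.

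Write $b=\gamma(b)\,y_{i_1}(a'_1)\cdots y_{i_l}(a'_l)$. Then $\varepsilon_i(b)=\sum_{i_r=i}a'_r$, so $\operatorname{val}a'_r\ge0$ for all $r$. Since $y_i(a)\in\mathcal U^+\alpha_i^\vee(a^{-1})\bar s_i\,\mathcal U^+$ and $b\in\mathcal U^+\bar w_\nu\,\mathcal U^+$, we have
$$\gamma(b)=\prod_r\beta_r'^\vee(a'_r),$$
where the $\beta'_r$ enumerate $\mathrm{Inv}(w_\nu^{-1})$. These roots pair negatively with $\tau\nu$, because $w_\nu^{-1}=\tau^{-1}\lambda^{-\tau\nu}$.

Hence $(\mathrm{wt}\,\xi,\tau\nu)\le0$, with equality only if $\xi=o$. The elements of $W_0\mu$ sum to zero, so equality holds. ∎

### 8.3. The path model

**Proposition 8.2.** *Let $\Lambda$ be dominant of level $s$. Every element of $B\otimes B(\Lambda)$ can be raised to $\xi_\Lambda\otimes u_\Lambda$, and $B\otimes B(\Lambda)\cong B(\tau\Lambda)$.*

*Proof.* For the first claim we use the energy argument of [KMN1]. If the right factor has $\tilde\varepsilon_i>0$, then the maximal power of $\tilde e_i$ raises it. So we can reach an element $\xi\otimes u_\Lambda$.

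If $\xi\ne\xi_\Lambda$, then $\tilde\varepsilon_i(\xi)>\langle\alpha_i,\Lambda\rangle$ for some $i$. In that case $\tilde e_i$ acts on the left factor of both $\xi\otimes u_\Lambda$ and $\xi\otimes\xi_{\tau^{-1}\Lambda}$. By Corollary 6.3(1), this lowers $\widehat J(\xi\otimes\xi_{\tau^{-1}\Lambda})$. Since $B$ is finite, the process ends at $\xi_\Lambda$.

The $j$-exchange preserves the product $g(\xi)Y_j(a)$, and this product determines $(\xi,a)$. By (3.3), the exchange is therefore an isomorphism of geometric crystals. It tropicalizes to an isomorphism $\mathcal X(0)\otimes\mathbb Z_j\cong\mathbb Z_{\tau j}\otimes\mathcal X(0)$ that sends $o\otimes0$ to $0\otimes o$. For a monomial $\mathbf f$ in the $\tilde f_i$ and large $N$, iterating gives
$$\mathbf f(o\otimes0^N)\longmapsto\mathbf f(0^N\otimes o)=\mathbf f(0^N)\otimes o.\tag{8.3}$$
By (K1), the rule $\mathbf f(o\otimes u_\infty)\mapsto\mathbf fu_\infty$ is thus a well-defined bijection onto $B(\infty)$ which preserves $\mathrm{wt}$, $\tilde\varepsilon$ and $\tilde\varphi$.

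Use (8.2) to embed $B\otimes B(\Lambda)$ in $T_{\tau\Lambda}\otimes\mathcal X(0)\otimes B(\infty)$. By the first claim and seminormality, the image is generated from $o\otimes u_\infty$ by applying $\tilde f_i$ only when $\tilde\varphi_i>0$. By (K1), it is isomorphic to $B(\tau\Lambda)$. ∎

This proves part (2).

*Regularity.* Let $I'\subsetneq I$, choose $m\notin I'$, and let $N=\langle\delta,\Lambda_m\rangle$. As an $I'$-crystal, $B_k(Ns)$ is isomorphic to $B_k(Ns)\otimes u_{s\Lambda_m}$. By Proposition 8.2, this is a union of $I'$-components of $B(s\Lambda_{\tau m})$.

The substitution $q\mapsto q^N$ embeds $B_k(s)$ in $B_k(Ns)$. It multiplies $\mathrm{wt}$, $\tilde\varepsilon$ and $\tilde\varphi$ by $N$, and turns $\tilde e_i$ into $\tilde e_i^N$. Each $I'$-component of $B_k(s)$ contains a highest element, so (K3) shows that it is a highest weight crystal. This completes part (1).

*Connectedness.* We argue as in [FSS, §6]. Using $R$, we may assume that $s\ge s'$. Let $\Lambda'$ be dominant of level $s'$. Raise $\xi\otimes\eta\otimes u_{\Lambda'}$ until its last two factors form the highest element of $B_{k'}(s')\otimes B(\Lambda')$. No raising operator acts on $u_{\Lambda'}$, so we may assume that $\eta$ is the element with $\tilde\varepsilon(\eta)=\Lambda'$ and $\tilde\varphi(\eta)=\tau'\Lambda'$.

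Put $\Lambda=\tau'\Lambda'+(s-s')\Lambda_0$. Since $\Lambda\ge\tilde\varphi(\eta)$, the operators that raise $\xi\otimes u_\Lambda$ to $\xi_\Lambda\otimes u_\Lambda$ also take $\xi\otimes\eta$ to $\xi_\Lambda\otimes\eta$. This proves part (3).

### 8.4. The character

The following lemma is a version, for Demazure crystals, of the descriptions of string cones in [BZ, BK2].

**Lemma 8.3.** *Let $\Lambda$ be dominant, and suppose the sequence in (K1) begins with a reduced word $\mathbf i$ of $w\in W$. Then $B_{w^{-1}}(\Lambda)$ consists of the sequences $(\operatorname{val}a,0,0,\dots)$ for which $b=Y_{\mathbf i}(a)\in L(w)$ satisfies*
$$v(b)\in U_w(\mathcal O),\qquad\operatorname{val}\chi_i(u(b))\ge-\langle\alpha_i,\Lambda\rangle\ \text{ for all }i.\tag{8.4}$$
*These conditions depend only on $\operatorname{val}a$.*

*Proof.* We use induction on the length of $w$, with the notation of Lemma 3.1. By parts (1) and (3) of that lemma, $b$ satisfies (8.4) if and only if $b''$ does and
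$$\tilde\varepsilon_j(b'')\le0,\qquad\tilde\varepsilon_j(b)\ge0,\qquad\tilde\varphi_j(b)\ge-\langle\alpha_j,\Lambda\rangle.$$
Let $m''$ be the vector of valuations of the coordinates of $b''$. The first inequality says that $(m'',0,0,\dots)$ is $j$-highest in $B(\infty)$. Assume that it holds.

Varying $c$ moves $b$ along its $e_j$-orbit. When $\tilde\varepsilon_j(b)=0$, we have $\operatorname{val}d=\operatorname{val}\kappa=0$, so $b$ has valuations $(m'',0)$ by Lemma 3.1(2). The solutions of (8.4) are therefore the vectors
$$\tilde f_j^{\,p}(m'',0),\qquad0\le p\le\tilde\varphi_j(m'',0)+\langle\alpha_j,\Lambda\rangle .$$
This is the recursion (K2). ∎

From now on let $w=w_\mu$, $t=1$ and $\Lambda=s\Lambda_0$. By Proposition 3.3, $B^\Lambda$ is defined in a $\mu$-chart by
$$\operatorname{val}\chi_k(v)\ge0,\qquad\operatorname{val}\chi_i(u)\ge-\langle\alpha_i,\tau\Lambda\rangle\ \text{ for all }i.$$
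By Lemma 8.3, it contains $\mathcal D(k,s)$. By (8.2), the weights in $B$ and in $\mathcal D(k,s)$ differ by $s\Lambda_0$. To prove part (4), it remains to show that every element of $B^\Lambda$ has a representative with $v\in U_w(\mathcal O)$.

For this we use the point
$$\varrho(\xi)=g(\xi)^{-1}p_0=n^{-1}p_{-\mu}\in\mathrm{Gr}^{-\mu}.$$
It lies in $C=N_\mu(F[[\pi]])\,p_{-\mu}$. The set $C$ is an affine space of dimension $l$. It is the preimage of the open $N^+$-orbit under the projection from $\mathrm{Gr}^{-\mu}$ to a partial flag variety.

**Lemma 8.4.** *The map $U_w\to C$, $v\mapsto n^{-1}p_{-\mu}$, defined by (3.7), is an isomorphism of varieties over $\mathbb Q$.*

*Proof.* An injective polynomial map between complex affine spaces of the same dimension is an isomorphism. So it suffices to prove injectivity.

Suppose $v_1$ and $v_2$ have the same image. Then $m=Dn_1n_2^{-1}D^{-1}$ is regular at $z$, so it lies in $G(F[\lambda])\cap\mathcal U^-$. By (3.7),
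$$v_1mv_2^{-1}=D\,n_{+,1}\,n_{+,2}^{-1}\,D^{-1}\in N_\mu(K)\cap\bar w^{-1}\mathcal U^+\bar w .$$
Thus $m\in\mathcal U^+$ by (3.6), and $m=1$ by (3.1). It follows that $v_1v_2^{-1}\in U_w\cap\bar w^{-1}\mathcal U^+\bar w=\{1\}$. ∎

Let $\xi\in\mathbb X_k(S,1)$ represent an element of $B^\Lambda$. A sequence of exchanges $g(\xi)Y=Y'g(\xi')$ gives
$$\varrho(\xi')=Y^{-1}\varrho(\xi).$$
We use this twice.

First take $Y=Y_{j_1}(1)\cdots Y_{j_N}(1)$ with $N$ large. By Proposition 8.2 and (8.3), $\xi'$ represents $o$. Its coordinates are units of $\mathcal O$, so $\varrho(\xi')\in C(\mathcal O)$. Since $Y\in G(\mathbb R[\lambda])$, it follows that $\varrho(\xi)$ is an $\mathcal O$-point of $\mathrm{Gr}^{-\mu}$. Let $\bar\varrho$ be its reduction modulo $q$.

Next take $Y\in L(w_0)$ with positive real coordinates, where $w_0$ is the longest element of $W_0$. For $j\in I_0$ we have $\operatorname{val}f_{\tau j}(\xi)\ge0$, because $\Lambda=s\Lambda_0$. Formula (7.1), in a chart with $\langle\alpha_j,\nu\rangle<0$, shows that these exchanges do not change the class of $\xi$ in $\mathcal X(0)$.

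The unipotent parts of such $Y$ are Zariski dense in $N^-$, and $N^+TN^-$ is dense in $G$. So we can choose $Y$ with $Y^{-1}\bar\varrho\in C$. Since $C$ is open, we then have $\varrho(\xi')\in C(\mathcal O)$. By Lemma 8.4, the representative $\xi'$ has $v\in U_w(\mathcal O)$.

Hence $B^\Lambda=\mathcal D(k,s)$, and the proof of Theorem 4.3 is complete. ∎
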